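\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\poly}{\mathrm{poly}}

\title{Fully Dynamic Maximal Independent Set:\\ An Unconditional Separation between Oblivious and Adaptive Adversaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A fully dynamic maximal independent set (MIS) algorithm keeps an MIS of an $n$-vertex graph up to date as edges come and go. Chechik and Zhang [FOCS 2019] and Behnezhad et al.\ [FOCS 2019] achieved poly-logarithmic update time against an oblivious adversary. That an adaptive adversary makes the problem harder has been known only under hypotheses on matrix multiplication, by work of Bernstein et al.\ [SODA 2026].

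We prove such a separation with no hypothesis. Against an oblivious adversary, an MIS can be maintained in $O((\log\log n)^2)$ expected time per update. Against an adaptive adversary, every deterministic or Las Vegas algorithm that maintains an MIS explicitly needs $\Omega(\sqrt{\log n/\log\log n})$ amortized time, even in the cell-probe model. To our knowledge this is the first super-constant unconditional lower bound on the amortized update time of MIS.

The lower bound comes from a general simulation: an adaptive adversary can delete and restore vertices using edge updates alone, with overhead proportional to the recourse of the algorithm. With the same idea we show that the adaptive problem is equivalent, up to a cubic loss, to dynamic subset union. So one has poly-logarithmic amortized time if and only if the other does.
\end{abstract}

\section{Introduction}
A set $M$ of vertices of a graph $G=(V,E)$ is a maximal independent set (MIS) if it spans no edge and every other vertex has a neighbor in it. In the fully dynamic problem $G$ starts with $n$ isolated vertices, an adversary inserts and deletes edges, and an MIS must be available after each update. The adversary is \emph{oblivious} if it fixes the updates in advance, and \emph{adaptive} if it may look at the current MIS before choosing the next one. A deterministic algorithm automatically copes with an adaptive adversary.

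The problem was raised by Censor-Hillel, Haramaty and Karnin~\cite{CHK16}. With $m$ denoting the number of edges, Assadi, Onak, Schieber and Solomon~\cite{AOSS18} gave deterministic amortized update time $O(\min\{n,m^{3/4}\})$, and the second term was lowered to $\tilde O(m^{2/3})$ in~\cite{GK21,DZ18}. Against an oblivious adversary progress was much faster. After the $\tilde O(\sqrt n)$ bound of~\cite{AOSS19}, Chechik and Zhang~\cite{CZ19} and Behnezhad et al.~\cite{BDH19} reached $O(\log^4 n)$, and a recent batch-dynamic algorithm does $O(\log^2n)$ expected work per update~\cite{BBD26}. Against an adaptive adversary the known bounds are still polynomial; the latest is $\tilde O(m^{5/8})$, by Chen, Fan and Zhang~\cite{CFZ26}.

Is obliviousness really needed? The question arises throughout dynamic algorithms, and provable gaps are rare. The first ones concerned specially designed problems under cryptographic assumptions~\cite{BKM22}, or inputs given by an oracle~\cite{BEF23}. Bernstein, Bhattacharya, Fischer, Kiss and Saranurak~\cite{BBF26} found the first gaps for natural problems with explicit input. They showed that adaptive MIS needs $n^{\omega-2-o(1)}$ time if Boolean matrix multiplication needs $n^{\omega-o(1)}$, and that combinatorial algorithms need $n^{1-o(1)}$ under the combinatorial version of this hypothesis. The first bound is empty if $\omega=2$, and the second covers only an informal class of algorithms. Their other separation, for maximal clique, assumes the 3SUM or the APSP hypothesis, and both have since been refuted~\cite{AV26}. It is therefore natural to ask for a separation that rests on no hypothesis.

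\subsection{Our contribution}
We give such a separation for MIS. We consider algorithms that are always correct and that maintain the MIS \emph{explicitly}: after each update they list the vertices that entered or left it, at a cost of at least one time unit each. The length of this list is the \emph{recourse} of the update.

\begin{definition}\label{def:amortized}
An algorithm has \emph{amortized time} $T$ and \emph{amortized recourse} $R$ against an adaptive adversary if there is a polynomial $P$ such that, for every $k$ and every adaptive adversary making $k$ updates, the expected total time is at most $P(n)+kT(n)$ and the expected total recourse is at most $P(n)+kR(n)$. We assume $1\le R\le T$. Amortized time is defined in the same way for other dynamic problems.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:main}
\begin{enumerate}[(a)]
\item Against an oblivious adversary, an MIS can be maintained on the word RAM so that every edge update takes $O((\log\log n)^2)$ expected time.
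\item Against an adaptive adversary, every algorithm with amortized time $T$ and amortized recourse $R$ satisfies $TR=\Omega(\log n/\log\log n)$. In particular
$$T=\Omega\Big(\sqrt{\log n/\log\log n}\Big).$$
This holds in the cell-probe model with $O(\log n)$-bit cells, and hence on the word RAM.
\end{enumerate}
\end{theorem}

So the adaptive complexity of MIS is not bounded by any polynomial in its oblivious complexity, and the algorithm in (a) cannot be derandomized without a superpolynomial slowdown.

Part (b) follows from a reduction. In \emph{independence testing} a fixed $n$-vertex graph $H$ is given for preprocessing, and all its vertices are off. An operation switches one vertex on or off, and the algorithm must then say whether the vertices that are on form an independent set.

\begin{theorem}\label{thm:switch}
If MIS on $10n$ vertices has amortized time $T$ and recourse $R$ against an adaptive adversary, then independence testing on $n$ vertices has amortized time $O(TR)$.
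\end{theorem}

The same technique identifies the adaptive problem up to a polynomial. In \emph{dynamic subset union} there are $n$ elements and $n$ sets, initially empty and off. An operation adds an element to a set, removes an element from a set, or switches a set on or off. The algorithm must then report an element that lies in no set that is on, or say that there is none.

\begin{theorem}\label{thm:equiv}
The following hold against adaptive adversaries.
\begin{enumerate}[(a)]
\item If dynamic subset union has amortized time $t(n)$, then MIS has amortized time $O(t(n))$ and amortized recourse $O(1)$.
\item If MIS on $N$ vertices has amortized time $T$ and recourse $R$, then for some $\rho=\Theta(R+\log N)$, dynamic subset union with $n=\lfloor N/8\rho\rfloor$ has amortized time $O(T\rho^2)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:equiv}
Against adaptive adversaries, MIS has poly-logarithmic amortized time if and only if dynamic subset union does. The same holds for time $n^{o(1)}$.
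\end{corollary}

With fixed sets, subset union is a form of dynamic orthogonal vectors, which Bhattacharya, Nanongkai and Saranurak~\cite{BNS20} showed to be hard for their dynamic analogue of NP. Our reductions also turn polynomial hardness into polynomial bounds, for all algorithms and with polynomial preprocessing. For example, an online product of a Boolean $n\times n$ matrix with a vector takes $O(n)$ operations of independence testing: switch on the columns in the vector, then switch each row on and off. If such products need amortized time $n^{1+\gamma}$, Theorem~\ref{thm:switch} gives $TR=\Omega(n^{\gamma})$ and $T=\Omega(n^{\gamma/2})$. The OMv conjecture~\cite{HKNS15} asserts $\gamma=1-o(1)$, but any $\gamma>0$ suffices.

\medskip
\noindent\textbf{What is not proved:} We do not determine the adaptive complexity of MIS, and we do not decide whether $\tilde O(\sqrt m)$ is attainable. The unconditional bound is sub-logarithmic. By Theorem~\ref{thm:equiv}(a), a cell-probe bound beyond poly-logarithmic would give one for subset union, which is out of reach of present techniques. Our lower bounds use explicit maintenance and do not cover structures that only answer membership queries.

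\medskip
\noindent\textbf{Closest earlier work:} Our algorithm maintains the random greedy MIS, as do~\cite{CZ19,BDH19}. Ordering adjacency lists by the time at which vertices are eliminated comes from~\cite{BDH19}, and our set of uncertain vertices is a variant of the influenced set of~\cite{CHK16}. The potential that bounds the work is new here. Using two copies of an instance to dislodge a stubborn vertex comes from~\cite{BBF26}. Our cell-probe argument is a version of the chronogram method~\cite{FS89} for verification queries, in the spirit of~\cite{HR03,AHR98}. We prove it in full because we need it for amortized Las Vegas algorithms.

\subsection{Technical overview}
\paragraph{The algorithm.} Run the greedy process on the old and the new graph side by side, and call a vertex \emph{uncertain} if the two runs may disagree on it. An update can be processed by touching only those edges at an uncertain vertex that were still alive when it became uncertain. Earlier analyses multiply a bound on the number of such vertices by a bound on their degrees, and lose logarithmic factors at each of $\log n$ scales. We instead give an uncertain vertex with $d$ alive neighbors the potential $d\ln(e^4\Delta/d)$, where $\Delta$ bounds all alive degrees. Uncertainty is expensive when it spreads to neighbors of large degree. But such neighbors are likely to be eliminated first, and the resulting drop in potential pays for the risk. An update then touches $O(\log\log n)$ edges in expectation.

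\paragraph{Deleting a vertex.} The difficulty in proving hardness is the freedom of the algorithm. It may keep any one vertex in the MIS forever, and an inserted edge only forces out one of two vertices. We cannot forbid a vertex, so we make it expensive to use. A switched-off vertex is joined to $r$ \emph{markers}, which must leave the MIS when it enters and return when it leaves. Whenever two switched-off vertices are in the MIS, the adversary joins them by an edge and removes the edge again. These two updates cost the algorithm $r$ changes. If $r$ exceeds its amortized recourse by a constant factor, this cannot go on for long. Once it stops, one of two copies of the graph holds an MIS of exactly the vertices that are on. Only this step uses adaptivity.

\paragraph{The cell-probe bound.} It remains to show that independence testing needs $\Omega(\log n/\log\log n)$ probes. One test can verify a guess for that many bits, each written in a different epoch. For each epoch we resample the execution, conditioned on what later epochs left in memory. This often changes the guessed bit, so the test must read a cell belonging to that epoch.

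\section{Preliminaries}
We write $N(x)$ for the neighborhood of $x$, and $N[x]=N(x)\cup\{x\}$. Given a bijection $\pi:V\to[n]$, the \emph{greedy process} starts with all vertices alive. In step $t$, if $x=\pi^{-1}(t)$ is alive, it is selected and the alive vertices of $N[x]$ are removed. The selected vertices form the \emph{greedy MIS}. Let $\tau(x)$ be the step in which $x$ is removed. It is the least value of $\pi$ on a selected vertex of $N[x]$. Thus $\tau(x)\le\pi(x)$, with equality exactly when $x$ is selected.

\begin{lemma}[\cite{AOSS19}, as stated in \cite{CZ19}]\label{lem:degree}
Let $\pi$ be uniformly random and $k\in[n]$. With probability at least $1-n^{-4}$, the vertices alive after step $k$ induce a graph of maximum degree $O(n\log n/k)$.
\end{lemma}

In the cell-probe model the memory consists of cells with $w=O(\log n)$-bit contents and addresses. Only reads and writes are charged, and nothing but the memory survives between operations. Each operation may use fresh random bits. Entropy $\Ent$ is measured in bits.

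Our reductions make a number of updates that depends on the algorithm's answers. The next lemma, proved in the appendix, allows this.

\begin{lemma}\label{lem:stopping}
An MIS algorithm with amortized time $T$ and recourse $R$ can be modified so that the following holds. If an adaptive adversary stops after a bounded random number $k$ of updates, the expected total time is at most $\poly(n)+O(T)\,\E[k]$, and the expected total recourse is at most $\poly(n)+4R\,\E[k]$.
\end{lemma}

\section{The Main Algorithm}\label{sec:alg}
This section proves Theorem~\ref{thm:main}(a).

\subsection{Data structure}
We choose $\pi$ uniformly at random once, and store the greedy MIS $M$ and all values $\tau(x)$. The \emph{key} of an edge $xy$ is $\min\{\tau(x),\tau(y)\}$. For both orientations of every edge we keep the triple $(x,\text{key},y)$ in one van Emde Boas tree~\cite{vEB77} over $[n]^3$, ordered lexicographically. An edge can then be inserted or deleted in $O(\log\log n)$ time. The edges at $x$ with key at least $s$ can be listed in $O(\log\log n)$ time per edge, plus one search. Initialization takes polynomial time.\footnote{With hashing the tree takes linear space and initialization takes $O(n)$ time. The time bound then becomes amortized.}

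\subsection{Update algorithm}
Let $uv$ be the updated edge, with $\pi(u)<\pi(v)$. Let $G_0$ be the graph without $uv$. For the rest of this section, neighborhoods refer to $G_0$. We write $M,\tau$ for the old values and $M',\tau'$ for the new ones.

The old and the new greedy process agree before step $\pi(u)$. If $u$ or $v$ has been removed by then, the edge $uv$ never matters and $\tau'=\tau$. This \emph{easy case} occurs exactly when $u\notin M$ or $\tau(v)<\pi(u)$.

Otherwise we follow both processes at once, using two disjoint sets: the vertices $A$ that are surely alive, and the \emph{uncertain} vertices $U$. Let $A_t,U_t$ be their values just before step $t$. Up to step $\pi(u)$, $A$ is the common set of alive vertices and $U$ is empty. Step $\pi(u)$ removes $N[u]$ from $A$ and moves $v$ from $A$ to $U$. A later step $t$, with $x=\pi^{-1}(t)$, acts as follows.
\begin{enumerate}[(i)]
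\item If $x\in A$, remove $N[x]$ from both $A$ and $U$.
\item If $x\in U$, remove $x$ from $U$ and move $N(x)\cap A$ from $A$ to $U$.
\item Otherwise do nothing.
\end{enumerate}
Let $S$ be the set of vertices that ever enter $U$, and let $s(x)<\pi(x)$ be the step in which $x\in S$ does so. Define
$$F=\{xy\in E(G_0)\mid x\in S,\ y\in A_{s(x)}\}.$$
Algorithm~\ref{alg:update} finds $S$ and $F$ by visiting only the steps $\pi(x)$ with $x\in S$. The call \textsf{Mark}$(x,s)$ marks $x$, puts it in a priority queue ordered by $\pi$, and lists the set $L(x)$ of neighbors joined to $x$ by an edge of key at least $s$. It also adds each listed edge $xy$ to scratch lists $L^+(x)$ and $L^+(y)$, which are cleared at the end. For an unmarked vertex, $\tau'$ is read as $\tau$.

\begin{algorithm}[ht]
\caption{\textsf{Update}$(u,v)$, where $\pi(u)<\pi(v)$}\label{alg:update}
if the update is a deletion, delete $uv$ from the tree\;
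\If{$u\in M$ and $\tau(v)\ge\pi(u)$}{
  \textsf{Mark}$(v,\pi(u))$\;
  if the update is an insertion, add $uv$ to $L^+(v)$\;
  \While{the queue is not empty}{
    extract the vertex $x$ of least $\pi$, and let $t=\pi(x)$\;
    \If{no unmarked $y\in L(x)\cap M$ has $\pi(y)<t$\label{line:test}}{
      \textsf{Mark}$(y,t)$ for every unmarked $y\in L(x)$ with $\tau(y)\ge t$\label{line:mark}\;
    }
    $\tau'(x)\leftarrow\min\big(\{t\}\cup\{\pi(y)\mid xy\in L^+(x),\ \pi(y)<t,\ \tau'(y)=\pi(y)\}\big)$\label{line:tau}\;
  }
  re-key the edges listed by \textsf{Mark}, update $\tau$ and $M$ on marked vertices, and report the changes\;
}
if the update is an insertion, insert $uv$ into the tree\;
\end{algorithm}

\subsection{Correctness}
\begin{lemma}\label{lem:invariant}
Before step $t$, every vertex of $A_t$ is alive in both processes, and every vertex outside $A_t\cup U_t$ has been removed in both. Hence $\tau'(x)=\tau(x)$ for $x\notin S$, and $\tau(x),\tau'(x)\ge s(x)$ for $x\in S$.
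\end{lemma}
\begin{proof}
In step $\pi(u)$ the processes differ only on $v$. Afterwards $u$ is gone, so both run on $G_0$. In case (i), $x$ is selected in both. In case (ii), $x$ is gone in both by the end of the step, and any other vertex removed in this step is a neighbor of $x$. In case (iii) neither process acts.
\end{proof}

\begin{lemma}\label{lem:correct}
Algorithm~\ref{alg:update} restores the data structure in time $O((1+|F|)\log\log n)$, where $F=\emptyset$ in the easy case.
\end{lemma}
\begin{proof}
Suppose $x\in S$ is marked with parameter $s(x)$. Keys are not changed until the end, so $L(x)$ consists of the neighbors $y$ with $\tau(y)\ge s(x)$. By Lemma~\ref{lem:invariant},
\begin{equation}\label{eq:list}
N(x)\cap A_{s(x)}\ \subseteq\ L(x)\ \subseteq\ A_{s(x)}\cup U_{s(x)}.
\end{equation}
We will also use the following fact:
\begin{equation}\label{eq:earlier}
\text{if $y\in N(x)\cap S$ and $s(y)<s(x)$, then $x\in A_{s(y)}$, so $xy\in F$ and $x\in L(y)$.}
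\end{equation}

We show by induction that when $x$ is extracted, with $t=\pi(x)$, the marked vertices are those $y\in S$ with $s(y)<t$, each marked with parameter $s(y)$. The vertex $x$ has left $U$ before step $t$ exactly when rule (i) was applied to some neighbor $y$ with $s(x)<\pi(y)<t$. Such a $y$ is in $L(x)\cap M$ and is never marked. Conversely, let $y\in L(x)\cap M$ be unmarked with $\pi(y)<t$. Then $y\notin S$, so $y\in A_{\pi(y)}$, and $\pi(y)=\tau(y)\ge s(x)$. Equality is impossible, since step $s(x)$ handles either a vertex of $S$ or, when $x=v$, the non-neighbor $u$. So $y$ removes $x$ from $U$. Hence line~\ref{line:test} tests whether $x\in U_t$. An unmarked vertex is in $A_t$ exactly when its $\tau$ is at least $t$. By \eqref{eq:list}, line~\ref{line:mark} therefore marks exactly $N(x)\cap A_t$. This completes the induction.

Consider line~\ref{line:tau}. Every marked $y$ with $\pi(y)<t$ has been extracted, so by induction all values $\tau'(y)$ that are read are correct. Every entry of $L^+(x)$ is an edge of the new graph. If $\tau'(x)=\pi(y)<t$ for a neighbor $y\in M'$ in $G_0$, then $\tau'(y)=\tau'(x)\ge s(x)$, so $y\in A_{s(x)}\cup U_{s(x)}$. By \eqref{eq:list} and \eqref{eq:earlier}, $xy$ is already in $L^+(x)$. The only other possible eliminating edge is an inserted $uv$, which was added by hand. So $\tau'(x)$ is correct.

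By \eqref{eq:list} and \eqref{eq:earlier}, the listed edges are exactly those of $F$, each listed at most twice. Let $xy\notin F$ be an edge of $G_0$ with $x\in S$. Then $y\notin A_{s(x)}$, and \eqref{eq:earlier} shows that $y\notin S$. Thus $\tau(y)=\tau'(y)<s(x)$, and the key of $xy$ does not change. So all keys are restored.

Finally, every vertex of $S\setminus\{v\}$ is joined by an edge of $F$ to the vertex that moved it to $U$, so $|S|\le|F|+1$. We perform $O(1+|F|)$ operations on the tree and on the queue, which is also a van Emde Boas tree.
\end{proof}

\subsection{Running time analysis}
The adversary is oblivious, so $G_0$ and $uv$ are independent of $\pi$. We first bound the work that follows step $\pi(u)$.

\begin{lemma}\label{lem:potential}
Condition on the first $t$ vertices of $\pi$, and suppose that $\pi(u)=t$ and that the easy case does not occur. Let $\Delta$ be the maximum degree of $G_0[A_t]$, and let $d_0\ge1$ be the degree of $v$ in it. Then
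$$\E[|F|]\le d_0\,\big(5+\ln(\Delta/d_0)\big).$$
If instead $d_0=0$, then $F=\emptyset$.
\end{lemma}
\begin{proof}
The last statement is immediate. Let $g(d)=d\ln(e^4\Delta/d)$ and $g(0)=0$. On $[0,\Delta]$ this function is increasing and concave, and $g(d)\ge4d$. For the current sets $A,U$ put $d(x)=|N(x)\cap A|$, which is at most $\Delta$ on $A\cup U$, and
$$\Phi=\sum_{x\in U}g(d(x)).$$
The \emph{cost} of a step is the number of edges that join a vertex it moves to $U$ with a vertex in $A$ just before the step. The costs add up to at least $|F|$. Step $t$ costs $d_0$ and leaves $\Phi\le g(d_0)$. In every later step the next vertex $z$ is uniform among the unprocessed vertices, which include $A\cup U$. Since $\Phi\ge0$, it suffices to show that cost plus change in $\Phi$, summed over all choices of $z$, is at most $0$.

For $x\in U$ and $y\in N(x)\cap A$, let $b_{xy}=|(N(y)\cap A)\setminus N(x)|$. Below, sums over $y$ range over $N(x)\cap A$.
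\begin{itemize}
\item Let $z=x\in U$. The cost is at most $\sum_y d(y)\le\sum_y(b_{xy}+d(x))$. Each $y$ adds the term $g(b_{xy})$ to $\Phi$, and no existing term increases.
\item Let $z\in A$. The cost is $0$. Fix $x\in U$ with $d(x)\ge1$. For the $d(x)$ choices $z\in N(x)$ the term of $x$ disappears, a total decrease of $\sum_y g(d(x))$. For $z\notin N(x)$, the value $d(x)$ drops by $|N(z)\cap N(x)\cap A|$. These drops add up to $\sum_y b_{xy}$, so by concavity the term of $x$ decreases by at least $g'(d(x))\sum_yb_{xy}$ in total.
\end{itemize}
Other choices of $z$ change nothing. Hence each pair $(x,y)$, with $b=b_{xy}$ and $d=d(x)$, contributes at most
$$b+d+g(b)-g(d)-b\,g'(d)\ =\ b\ln(e^2d/b)+d-g(d)\ \le\ ed+d-4d\ <\ 0 .$$
Here we used $g'(d)=\ln(e^4\Delta/d)-1$, and that $b\ln(e^2d/b)$, read as $0$ for $b=0$, is largest at $b=ed$.
\end{proof}

\begin{lemma}\label{lem:work}
For every update, $\E[|F|]=O(\log\log n)$.
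\end{lemma}
\begin{proof}
Name the endpoints $u,v$ in advance. We bound the contribution of the event $\pi(u)<\pi(v)$; the other order is symmetric. Let $B_t$ be the set of vertices alive before step $t$ of the greedy process on $G_0$, and let $\Delta_t$ be the maximum degree of $G_0[B_t]$. Let $d_t=|N(v)\cap B_t|$ if $u,v\in B_t$, and $d_t=0$ otherwise.

We leave the easy case with $\pi(u)=t$ exactly when $u,v\in B_t$ and $u$ comes next, and then $A_t=B_t$. Given the first $t-1$ steps, a particular alive vertex comes next with probability $p_t=1/(n-t+1)$. For any $\lambda\ge1$ we have $d\ln(\Delta/d)\le d\ln\lambda+\Delta/\lambda$. So Lemma~\ref{lem:potential} bounds the contribution by
$$(5+\ln\lambda)\sum_t p_t\,\E[d_t]\ +\ \frac1\lambda\sum_t p_t\,\E[\Delta_t].$$
The term $p_t\E[d_t]$ is the probability that $u,v\in B_t$ and step $t$ selects a neighbor of $v$. This happens for at most one $t$, so the first sum is at most $1$. By Lemma~\ref{lem:degree}, the second sum is at most
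$$O(1)+O(\log n)\sum_{t=2}^n\frac{n}{(t-1)(n-t+1)}=O(\log^2n).$$
Take $\lambda=\log^2n$.
\end{proof}

Lemmas~\ref{lem:correct} and~\ref{lem:work} prove Theorem~\ref{thm:main}(a).

\section{The Main Lower Bound}\label{sec:lower}
Fix an MIS algorithm for $N$ vertices with amortized time $T$ and recourse $R$ against an adaptive adversary, modified as in Lemma~\ref{lem:stopping}. Let $M$ be its current MIS. Graphs with fewer than $N$ vertices are padded with isolated vertices.

\subsection{Simulating vertex updates}\label{sec:switch}
A \emph{duel} takes two vertices of $M$, inserts the edge between them, and deletes it again. At least one of the two must leave $M$ upon the insertion.

\begin{lemma}\label{lem:duels}
Suppose an adaptive procedure makes at most $K$ updates outside duels, and each of its duels causes at least $12R$ changes to $M$. Then the expected number of duels is at most $K+\poly(N)$, and the MIS algorithm spends expected time $O(KT)+\poly(N)$.
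\end{lemma}
\begin{proof}
Halt the procedure once it has made $Q_0$ duels, and let $Q\le Q_0$ be the number made. By Lemma~\ref{lem:stopping},
$$12R\,\E[Q]\le\poly(N)+4R\,(K+2\E[Q]),$$
so $\E[Q]\le K+\poly(N)$. The time bound follows from the same lemma. Neither bound depends on $Q_0$, so we may let $Q_0\to\infty$.
\end{proof}

\paragraph{The gadget.} Let $r$ be a power of two. A \emph{group} is a set of at most $r$ vertices, each on or off. It comes with $2r$ new vertices, its \emph{markers}, indexed by the vectors $z\in\mathbb F_2^{\log_2(2r)}$. Give the vertices $x$ of the group distinct nonzero vectors $c_x$, and let $\mu(x)=\{z\mid\langle c_x,z\rangle=1\}$. Any two of the sets $\emptyset,\mu(x),\mu(x'),\dots$ differ in exactly $r$ markers.

While $x$ is off, we join it to the markers in $\mu(x)$ and to all other off vertices of its group. Markers have no other edges, and the gadget adds no edges at vertices that are on. Switching a vertex takes at most $2r$ edge updates. An off vertex in $M$ is called an \emph{intruder}.

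\begin{lemma}\label{lem:gadget}
Suppose that an intruder leaves $M$ because of an inserted edge that touches no marker. Then at least $r$ markers change their membership in $M$.
\end{lemma}
\begin{proof}
The off vertices of a group form a clique, so the group has at most one intruder. By independence and maximality, the markers outside $M$ are exactly $\mu(x)$ if the intruder is $x$, and there are none if there is no intruder. So this set changes from $\mu(x)$ to $\emptyset$ or to some other $\mu(x')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:switch}]
Let $N=10n$, and let $r$ be the least power of two with $r\ge12R$. If $r>n$, we simply count the edges among the on vertices in $O(n)=O(R)$ time per switch. Otherwise split $V(H)$ into $\lceil n/r\rceil$ groups and add the gadget to each. An edge of $H$ stays present whether or not the gadget asks for it. Give two disjoint copies of the result to the MIS algorithm. They have at most $2(n+2r\lceil n/r\rceil)\le N$ vertices.

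To switch a vertex, update the gadget in both copies. Then, as long as both copies contain an intruder, hold a duel between one intruder from each.

When this stops, some copy has no intruder. In that copy the on vertices have only their $H$-neighbors, and no off vertex is in $M$. So the on vertices in $M$ form an MIS of the subgraph of $H$ induced by the on vertices. This subgraph has no edge exactly when all of them are in $M$. We maintain the intruders of each copy, and the number of its on vertices outside $M$, in $O(1)$ time per switch and per reported change. This gives the answer.

Building the graph and performing $k$ switches takes $K\le\poly(n)+4rk$ updates outside duels. By Lemma~\ref{lem:gadget} each duel causes at least $r\ge12R$ changes. Lemma~\ref{lem:duels} bounds the expected total time by $\poly(n)+O(kTR)$.
\end{proof}

The reduction works on the word RAM and in the cell-probe model alike. It also applies if the algorithm keeps $M$ as a packed bit array instead of listing changes: use only one vertex from each word of the array, which costs a factor $w$ in the number of vertices.

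\subsection{A cell-probe bound for independence testing}
\begin{lemma}\label{lem:cell}
For every large $n$ there is an $n$-vertex graph $H$ on which every always-correct algorithm for independence testing makes $\Omega(\log n/\log\log n)$ amortized probes in expectation.
\end{lemma}

\paragraph{The graph.} Let $\beta=6wk^2$, where $k$ is the largest integer with $3(2\beta)^k\le n$. Then $k=\Omega(\log n/\log\log n)$. Put $n_0=0$ and $n_i=\beta^i$ for $i\in[k]$. We store $k$ arrays of bits, where array $i$ has positions $0,\dots,n_i-1$.

The graph has a vertex $(i,j,b)$ for each array $i$, position $j$ and bit $b$. It is on exactly when that position holds $b$. There is also a vertex $q_{\ell,y}$ for each $0\le\ell<n_k$ and $y\in\{0,1\}^k$. Its neighbors are the vertices $(i,\ell\bmod n_i,1-y_i)$ for $i\in[k]$. There are no other edges, and we pad with isolated vertices. Switching on $q_{\ell,y}$ keeps the on vertices independent exactly when, for every $i$, position $\ell\bmod n_i$ of array $i$ holds $y_i$.

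\paragraph{The operations.} First set all bits to $0$. Then perform rounds $s=0,1,2,\dots$, each made of four switches.
\begin{enumerate}[(1)]
\item Let $i=(s\bmod k)+1$. Write a fresh random bit to position $\lfloor s/k\rfloor\bmod n_i$ of array $i$, by switching the old vertex off and the new one on.
\item Choose $\ell$ uniformly, and let $y$ be the true bits at the positions that $\ell$ selects. Switch $q_{\ell,y}$ on, and then off. We call the first of these switches the \emph{test} of the round.
\end{enumerate}
Let $c_s$ be the expected number of probes in round $s$.

\begin{lemma}\label{lem:epochs}
Let $s\ge kn_k$, and let $L_i=\sum_{s-kn_i<s'\le s}c_{s'}$. Then
$$c_s\ \ge\ \frac k4-6w\sum_{i=1}^k\frac{L_{i-1}}{n_i}.$$
\end{lemma}
\begin{proof}
Let $X$ be the random execution, including coins and preprocessing, up to just before the test of round $s$. \emph{Epoch $i$} is the part of $X$ in rounds $s'$ with $s-kn_i<s'\le s-kn_{i-1}$, so epoch $1$ is the most recent. Let $W_i(X)$ be the set of cells written in epoch $i$.

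The last $kn_i$ rounds write each position of array $i$ exactly once. So epoch $i$ writes $m_i=n_i-n_{i-1}$ positions of array $i$ that are not overwritten later. Let $a_i(X)$ be the string of these bits. It is uniform and independent of the history before epoch $i$.

We define sets of cells $\emptyset=C_0\subseteq C_1\subseteq\dots\subseteq C_k$ such that $C_i\supseteq W_1(X)\cup\dots\cup W_i(X)$. Given $C_{i-1}$, let $D_i$ be this set together with the contents of its cells at the end of $X$. Let $Z_i$ consist of $D_i$ and the history before epoch $i$. Draw a second execution $X_i$ from the conditional distribution of $X$ given $Z_i$, independently of everything so far given $Z_i$. Set
$$C_i=C_{i-1}\cup W_i(X)\cup W_i(X_i).$$
The pairs $(X,Z_i)$ and $(X_i,Z_i)$ have the same distribution. This has two consequences.

First, $\E|W_i(X_i)|=\E|W_i(X)|$, so $\E|C_i|\le2L_i$. We can encode $D_i$ with $2w+1$ bits per cell and one final bit. Hence $\Ent(D_i)\le6wL_{i-1}+1$.

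Second, almost surely $X_i$ has the same history as $X$ before epoch $i$, writes only cells of $C_{i-1}$ after epoch $i$, and ends with the same contents as $X$ in $C_{i-1}$. So \emph{the final memories of $X$ and $X_i$ differ only within $C_i\setminus C_{i-1}$}.

The strings $a_i(X)$ and $a_i(X_i)$ are independent and identically distributed given $Z_i$. Two independent bits of bias $p$ differ with probability $2p(1-p)$. This is at least $h(p)-\frac12$, where $h$ is the binary entropy, because $h(p)\le1-(1-2p)^2/2$. Summing over positions and using subadditivity of entropy, the expected Hamming distance between the two strings is at least
$$\Ent(a_i(X)\mid Z_i)-\frac{m_i}2\ \ge\ \frac{m_i}2-\Ent(D_i)\ \ge\ \frac{m_i}2-1-6wL_{i-1}.$$

Now perform the test of round $s$. The position $\ell\bmod n_i$ is uniform and independent of $X$ and $X_i$. Suppose the two executions hold different bits at this position of array $i$. Then switching on $q_{\ell,y}$, with $y$ taken from $X$, has different correct answers after $X$ and after $X_i$. Run this operation on both memories with the same coins. The algorithm is always correct, so the run after $X$ must read a cell on which the memories differ. Therefore the test probes $C_i\setminus C_{i-1}$ with probability at least
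$$\frac{m_i/2-1-6wL_{i-1}}{n_i}\ \ge\ \frac14-\frac{6wL_{i-1}}{n_i},$$
where we used $\beta\ge6$. The sets $C_i\setminus C_{i-1}$ are disjoint, so we may sum over $i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cell}]
Let $t$ be the amortized number of probes, and let $\Sigma=\sum_{s<J}c_s$. Then $\Sigma\le4tJ+\poly(n)$. Sum Lemma~\ref{lem:epochs} over $kn_k\le s<J$. Each $c_{s'}$ appears in $L_{i-1}$ for at most $kn_{i-1}$ values of $s$, so
$$\Sigma\ \ge\ (J-kn_k)\frac k4-6w\sum_{i=1}^k\frac{kn_{i-1}}{n_i}\,\Sigma\ \ge\ (J-kn_k)\frac k4-\Sigma,$$
by the choice of $\beta$. Letting $J\to\infty$ gives $t\ge k/32$.
\end{proof}

Theorem~\ref{thm:switch} and Lemma~\ref{lem:cell} give $TR=\Omega(\log n/\log\log n)$. Since $R\le T$, this proves Theorem~\ref{thm:main}(b).

\section{Equivalence with Dynamic Subset Union}
\begin{proof}[Proof of Theorem~\ref{thm:equiv}(a)]
Take the vertices as elements and the closed neighborhoods as sets, with $N[x]$ on exactly when $x\in M$. An edge update changes two memberships. If an inserted edge has both ends in $M$, we remove one end from $M$. Then, while an uncovered element $x$ is reported, we add $x$ to $M$. This keeps $M$ independent and ends with $M$ maximal. Over $k$ updates there are at most $k$ removals, and so at most $n+k$ additions. The total is $O(n+k)$ operations and $O(n+k)$ recourse.
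\end{proof}

For the converse we must also stop the algorithm from selecting an element that is covered. We represent each set by many vertices, and let them serve as markers for the elements.

\begin{proof}[Proof of Theorem~\ref{thm:equiv}(b)]
Let $\rho_0$ be the least power of two with $\rho_0\ge8\ln N$, and let $\rho$ be the least power of two with $\rho\ge\max\{48R,\rho_0\}$. We choose sets $J(x)\subseteq[\rho]$, one for each element $x$, such that any two of $\emptyset,J(x),J(x'),\dots$ differ in at least $\rho/4$ positions. By Hoeffding's inequality, a Hamming ball of radius $\rho_0/4$ contains at most a $1/N$ fraction of $\{0,1\}^{\rho_0}$. So $n+1$ words with pairwise distance at least $\rho_0/4$, starting from zero, can be found greedily in polynomial time. Repeat each coordinate $\rho/\rho_0$ times.

\paragraph{The graph.} The elements form a clique. Each set $Y$ is represented by vertices $(Y,1),\dots,(Y,\rho)$, which are on or off together with $Y$. They form one group of the gadget of Section~\ref{sec:switch}, with $r=\rho$. An element $x$ is adjacent to $(Y,j)$ exactly when $x\in Y$ and $j\in J(x)$. We take two disjoint copies of this graph, with at most $2(n+3\rho n)\le N$ vertices in total. Changing a membership takes $O(\rho)$ edge updates, and switching a set takes $O(\rho^2)$.

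\paragraph{Answering.} Call a copy \emph{clean} if it has no intruder and all its on vertices are in $M$. A clean copy gives the answer. If some element $x$ is in $M$, then $x$ lies in no set that is on, because $J(x)\ne\emptyset$. If no element is in $M$, then every element has a neighbor $(Y,j)$ in $M$. This neighbor is on, so every element is covered.

A copy that is not clean has an \emph{offender}. If the copy has an intruder, we take that. Otherwise some on vertex $(Y,j)$ is outside $M$. Its only neighbors are elements, so the unique element $x$ in $M$ belongs to $Y$, and we take $x$. After each operation, as long as neither copy is clean, we hold a duel between their offenders. Cleanliness and offenders can be tracked in $O(1)$ time per reported change and per switched vertex.

\paragraph{Running time.} If an intruder leaves $M$ in a duel, Lemma~\ref{lem:gadget} gives at least $\rho$ changes. Suppose an offending element $x$ leaves, and let $Y\ni x$ be on. Before the duel, the indices $j$ with $(Y,j)\notin M$ form the set $J(x)$. After the insertion they form $J(x')$, if a new element $x'\in Y$ is in $M$, and $\emptyset$ otherwise. In all cases there are at least $\rho/4\ge12R$ changes. By Lemma~\ref{lem:duels}, $k$ operations take expected time $\poly(N)+O(kT\rho^2)$.
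\end{proof}

Corollary~\ref{cor:equiv} follows because $R\le T$. For algorithms with recourse $n^{o(1)}$, both reductions lose only a factor $n^{o(1)}$, so in that regime the two problems have the same exponent.

\begin{thebibliography}{99}
\bibitem{AV26} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.
\bibitem{AHR98} S.~Alstrup, T.~Husfeldt, and T.~Rauhe. Marked ancestor problems. In \emph{FOCS}, 1998.
\bibitem{AOSS18} S.~Assadi, K.~Onak, B.~Schieber, and S.~Solomon. Fully dynamic maximal independent set with sublinear update time. In \emph{STOC}, 2018.
\bibitem{AOSS19} S.~Assadi, K.~Onak, B.~Schieber, and S.~Solomon. Fully dynamic maximal independent set with sublinear in $n$ update time. In \emph{SODA}, 2019.
\bibitem{BEF23} M.~Bateni, H.~Esfandiari, H.~Fichtenberger, M.~Henzinger, R.~Jayaram, V.~Mirrokni, and A.~Wiese. Optimal fully dynamic $k$-center clustering for adaptive and oblivious adversaries. In \emph{SODA}, 2023.
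\bibitem{BDH19} S.~Behnezhad, M.~Derakhshan, M.~Hajiaghayi, C.~Stein, and M.~Sudan. Fully dynamic maximal independent set with polylogarithmic update time. In \emph{FOCS}, 2019.
\bibitem{BKM22} A.~Beimel, H.~Kaplan, Y.~Mansour, K.~Nissim, T.~Saranurak, and U.~Stemmer. Dynamic algorithms against an adaptive adversary: generic constructions and lower bounds. In \emph{STOC}, 2022.
\bibitem{BBF26} A.~Bernstein, S.~Bhattacharya, N.~Fischer, P.~Kiss, and T.~Saranurak. Separations between oblivious and adaptive adversaries for natural dynamic graph problems. In \emph{SODA}, 2026. arXiv:2510.20341.
\bibitem{BNS20} S.~Bhattacharya, D.~Nanongkai, and T.~Saranurak. Coarse-grained complexity for dynamic algorithms. In \emph{SODA}, 2020.
\bibitem{BBD26} G.~Blelloch, A.~Brady, L.~Dhulipala, J.~Fineman, and J.~Lo. Parallel batch-dynamic maximal independent set. arXiv:2604.07515, 2026.
\bibitem{CHK16} K.~Censor-Hillel, E.~Haramaty, and Z.~Karnin. Optimal dynamic distributed MIS. In \emph{PODC}, 2016.
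\bibitem{CZ19} S.~Chechik and T.~Zhang. Fully dynamic maximal independent set in expected poly-log update time. In \emph{FOCS}, 2019. arXiv:1909.03445.
\bibitem{CFZ26} H.~Chen, S.~Fan, and T.~Zhang. Faster dynamic maximal independent set against adaptive adversaries. arXiv:2611.05932, 2026.
\bibitem{DZ18} Y.~Du and H.~Zhang. Improved algorithms for fully dynamic maximal independent set. arXiv:1804.08908, 2018.
\bibitem{FS89} M.~Fredman and M.~Saks. The cell probe complexity of dynamic data structures. In \emph{STOC}, 1989.
\bibitem{GK21} M.~Gupta and S.~Khan. Simple dynamic algorithms for maximal independent set, maximum flow and maximum matching. In \emph{SOSA}, 2021.
\bibitem{HKNS15} M.~Henzinger, S.~Krinninger, D.~Nanongkai, and T.~Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. In \emph{STOC}, 2015.
\bibitem{HR03} T.~Husfeldt and T.~Rauhe. New lower bound techniques for dynamic partial sums and related problems. \emph{SIAM Journal on Computing}, 32(3), 2003.
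\bibitem{vEB77} P.~van Emde Boas. Preserving order in a forest in less than logarithmic time and linear space. \emph{Information Processing Letters}, 6(3), 1977.
\end{thebibliography}

\appendix
\section{Missing Proofs}
\subsection{Proof of Lemma~\ref{lem:stopping}}
\begin{proof}
Let $P$ be the polynomial of Definition~\ref{def:amortized}, and let $L$ be an integer with $\max\{P(n),n^2\}\le L\le\poly(n)$. Cut the updates into phases of length $L$, and keep a separate copy of the graph. At the start of a phase we discard the running instance, start a new one with fresh coins, and insert the current edges into it. We report the net change of the MIS. If we record the distinct cells that an instance writes, its memory can be reset at constant overhead.

Condition on everything before a phase. The new instance faces an adaptive adversary that makes at most $n^2+L\le2L$ updates. Extending this adversary to exactly $2L$ updates can only increase the costs. So the expected time of the phase is $O(P(n)+n^2+2LT)=O(LT)$. Its expected recourse is at most $n+P(n)+2LR\le4LR$.

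Whether a phase starts is determined by what happened before it, and at most $1+k/L$ phases start. Summing over phases, the expected total time is $O(LT)(1+\E[k]/L)$, and the expected total recourse is at most $4LR(1+\E[k]/L)$. We may assume $T\le\poly(n)$, since an MIS can be recomputed from scratch in polynomial time. The lemma follows.
\end{proof}

\end{document}
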